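\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Thm}[subsubsection]{Theorem}
\newtheorem{Pp}[subsubsection]{Proposition}
\newtheorem{Lm}[subsubsection]{Lemma}
\newtheorem{Cor}[subsubsection]{Corollary}
\newcommand{\ssec}{\subsection}
\newcommand{\sssec}{\subsubsection}
\newcommand{\on}{\operatorname}
\newcommand{\Whit}{\on{Whit}^{\kappa}_x}
\newcommand{\Rep}{\on{Rep}(U_q(\check G))}
\newcommand{\Gr}{\on{Gr}}
\newcommand{\RG}{\on{R\Gamma}}
\newcommand{\Tor}{\on{Tor}}
\newcommand{\Ext}{\on{Ext}}
\newcommand{\Conf}{\on{Conf}}
\newcommand{\ev}{\mathit{ev}}
\newcommand{\A}{\mathbb A}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
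\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\ff}{\mathbf f}
\newcommand{\se}{\mathsf e}
\newcommand{\sK}{\mathsf K}
\newcommand{\sD}{\mathsf D}
\newcommand{\sN}{\mathsf N}
\newcommand{\ir}{{}_ir}

\begin{document}

\title{Twisted Whittaker categories and quantum groups at all roots of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

\sssec{Motivation}
Let $G$ be a connected reductive group, with $[G,G]$ simply-connected, over an algebraically closed field $k$ of characteristic $p>0$. A metaplectic datum for $G$ determines a quadratic form $\varrho$ on the coweights and a category $\Whit$ of twisted Whittaker perverse sheaves. The main theorem of Lysenko (\cite{L}, Theorem~4.11.5) gives an exact functor $\overline{\mathbb F}$ from this category to factorizable sheaves.

That theorem is conditional. It needs the \emph{subtop cohomology property}, which is the vanishing of the next-to-top cohomology of a rank one local system on intersections of opposite semi-infinite orbits. Lysenko proves the property for most $\varrho$. He conjectures it whenever $\varrho(\alpha_i)\notin\ZZ$ for all simple coroots $\alpha_i$ (\cite{L}, Conjecture~1.1.2).

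\sssec{Gaitsgory's conjecture}
Behind this construction is the conjecture of Gaitsgory and Lurie that $\Whit$ is equivalent to the category $\Rep$ of finite-dimensional representations of Lusztig's quantum group. It is known in the untwisted case \cite{FGV}, and when $q$ is not a root of unity \cite{G1}. At roots of unity the closest earlier results are the following.

Gaitsgory \cite{G2} proves the subtop property when $q$ \emph{avoids small torsion}. Under the same hypothesis he identifies the direct image of the basic Whittaker sheaf on Zastava spaces with the factorization algebra of Lusztig's quantum group. The hypothesis excludes all forms with some $\varrho(\alpha_i)\in\ZZ$, and certain small orders in the non-simply-laced types.

Campbell, Dhillon and Raskin \cite{CDR} identify twisted Whittaker $D$-modules in characteristic zero with Kac--Moody modules, at levels whose denominator is prime to the bad primes. Where the Kazhdan--Lusztig equivalence \cite{KL} is available, this gives the $D$-module form of the conjecture. Gaitsgory and Lysenko \cite{GL} treat the small quantum group. Yang \cite{Y} treats affine flags and the mixed quantum group, for $q$ avoiding small torsion. A counterpart for Grothendieck groups is in \cite{BP}.

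\sssec{Main results}
We prove the equivalence $\Whit\simeq\Rep$ for every metaplectic datum and every $p$ (Theorem~\ref{ThA}). We also compute, in all degrees, the cohomology that enters the subtop property (Theorem~\ref{ThB}). For the basic object in the untwisted case this computation is due to Raskin \cite{Ra}.

We deduce a necessary and sufficient condition for the subtop property (Theorem~\ref{ThC}). Lysenko's conjecture is true with one exception: it is false in type $G_2$ when $\varrho$ is a half-integer on the short coroots. The class responsible for this corresponds to the extra generator of Lusztig's algebra found by Lentner \cite{Le}.

Our equivalence is one of highest weight categories. The conjecture of Gaitsgory and Lurie also asks for compatibility with factorization and with Hecke functors. We do not prove these compatibilities.

\sssec{Method}
We take the cohomology of factorizable perverse sheaves along a ray in the complex plane, as in \cite{BFS}. The products and coproducts on such cohomology, and the description of stalks by bar complexes, follow \cite{KS} and \cite{G2}. The deformation of the twist over a power series ring comes from \cite{G2}. A pair of direct images exchanged by duality, and a concluding highest weight argument, are used in \cite{GL} and \cite{Y}.

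Three further steps remove the restrictions on $q$. First, the $!$ and $*$ direct images have the same cohomology along the ray, so this cohomology carries the divided powers of both $E_i$ and $F_i$. Second, a contracting action on Zastava spaces shows that standard objects give cyclic lattices. Third, Lusztig's braid symmetries identify these lattices, uniformly in $q$.

\sssec{Notation}
We keep the notation of \cite{L}, which we always cite together with its erratum. Thus $\Lambda$ is the coweight lattice, $\Lambda^+$ the dominant coweights, and $\Lambda^{pos}$ the $\ZZ_+$-span of the simple coroots $\alpha_i$. The simple roots are $\check\alpha_i$. Put $|\nu|=\langle\nu,\check\rho\rangle$ and $\se=\overline{\mathbb Q}_\ell$. The Artin--Schreier sheaf is $\cL_\psi$.

We take the curve $X=\mathbb P^1$, with coordinate $z$ and marked point $x=0$. The Whittaker category does not depend on the curve (\cite{G3}, \cite{GL}). For $\lambda\in\Lambda^+$ write $\Delta_\lambda=\cF_{x,\lambda,!}$ and $\nabla_\lambda=\cF_{x,\lambda,*}$ for the two extensions of the irreducible Whittaker sheaf from the stratum $\mathfrak M_{x,\lambda}$. One has $\Delta_0=\nabla_0=\cF_\emptyset$ (\cite{L}, Sections~2.3 and 2.4).

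\sssec{Input data}
The metaplectic datum of \cite{L} provides an integer $N$ prime to $p$, a Kummer sheaf $\cL_\zeta$ of order $N$, and a Weyl-invariant even form $\bar\kappa$ on $\Lambda$. We write $(\ ,\ )$ for $\bar\kappa$, so that $\varrho(\mu)=(\mu,\mu)/2N$. Adding $2N$ times a multiple of the Killing form does not change the gerbe. We therefore assume the form positive definite on the coroot lattice. Put $d_i=(\alpha_i,\alpha_i)/2$; then $(\alpha_i,\mu)=d_i\langle\mu,\check\alpha_i\rangle$.

Fix $q\in\se$ such that $q^2$ is a primitive $N$-th root of unity, and put $q_i=q^{d_i}$. The order of $q_i^2$ is the denominator of $\varrho(\alpha_i)$.

\sssec{Quantum groups}\label{sec_q}
Let $\ff$ be Lusztig's algebra over $\mathbb Q(v)$ for the Cartan datum $(\alpha_i,\alpha_j)$, with generators $\theta_i$ \cite{Lu}. Put $v_i=v^{d_i}$. Let $\ff_\ZZ$ be the $\ZZ[v^{\pm1}]$-subalgebra generated by the divided powers $\theta_i^{(m)}$. The operators $\ir$ and the nondegenerate form $\{\ ,\ \}$ on $\ff$ satisfy
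\begin{equation}\label{eq_ir}
\ir(\theta_jy)=v^{(\alpha_i,\alpha_j)}\theta_j\,\ir(y)+\delta_{ij}y,\qquad
\{\theta_iy,y'\}=(1-v_i^{-2})^{-1}\{y,\ir(y')\}.
\end{equation}
We write $y\mapsto y^\pm$ for the two embeddings of $\ff$ in the quantum group, so that $\theta_i^+=E_i$ and $\theta_i^-=F_i$.

We use Lusztig's symmetries $T_i$, in the version for which $y\in\ff$ and $T_i^{-1}y\in\ff$ imply $\ir(y)=0$. Here $\ff$ may be either half of the quantum group, with the corresponding version of $T_i$. A reduced word $i_1,\dots,i_n$ for $w_0$ gives root vectors $\theta_{\beta_s}=T_{i_1}\cdots T_{i_{s-1}}\theta_{i_s}$. The PBW monomials $\theta_{\beta_1}^{(c_1)}\cdots\theta_{\beta_n}^{(c_n)}$ form an orthogonal basis of $\ff_\ZZ$, with norms $\prod_s\prod_{t=1}^{c_s}(1-v_{i_s}^{-2t})^{-1}$ (\cite{Lu}, 38.1.6, 38.2.3, 41.1).

Let $\ff^*_\ZZ$ be the lattice dual to $\ff_\ZZ$. It is a subalgebra, because $\ff_\ZZ$ is stable under the coproduct. It has a basis of ordered monomials in the elements $(v_{i_s}-v_{i_s}^{-1})\theta_{\beta_s}$. In particular $\ff^*_\ZZ\subset\ff_\ZZ$. Write $\ff_q$ and $\ff^*_q$ for the specializations to $\se$ at $v=q$.

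By $\Rep$ we mean the finite-dimensional unital modules over Lusztig's modified form $\dot{\mathbf U}$ at $v=q$, with weight lattice $\Lambda$. The Weyl and dual Weyl modules are $W(\lambda)$ and $H(\lambda)$. The algebra $\ff_q^*$ acts on them by lowering operators, through $\ff^*_q\to\ff_q$ and $y\mapsto y^-$.

\section{Statement of the results}

\ssec{}
No condition on $\varrho$ is imposed in the following three theorems.

\begin{Thm}\label{ThA}
There is an equivalence of abelian categories $\Phi:\Whit\to\Rep$ such that $\Phi(\Delta_\lambda)\simeq W(\lambda)$ and $\Phi(\nabla_\lambda)\simeq H(\lambda)$ for all $\lambda\in\Lambda^+$.
\end{Thm}

For $\lambda\in\Lambda^+$ and $\mu\le\lambda$ consider the intersection of semi-infinite orbits $Y^\mu_\lambda=\Gr^\lambda_B\cap\Gr^\mu_{B^-}$. It has dimension $|\lambda-\mu|$. It carries the Whittaker function $\ev:Y^\mu_\lambda\to\A^1$, and the ratio $\gamma:Y^\mu_\lambda\to\Gm$ of the trivializations of the metaplectic line bundle over the two orbits (\cite{L}, Section~4.12). Put
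$$
C^\mu_\lambda=\RG_c(Y^\mu_\lambda,\ev^*\cL_\psi\otimes\gamma^*\cL_\zeta).
$$
The subtop cohomology property says that $C_0^{-\nu}$ lies in degrees $\le2|\nu|-2$ for every $\nu>0$ other than a simple coroot.

\begin{Thm}\label{ThB}
For all $\lambda\in\Lambda^+$, $\mu\le\lambda$ and $m\in\ZZ$,
$$
H^{2|\lambda-\mu|-m}(C^\mu_\lambda)\simeq\Tor_m^{\ff^*_q}(\se,W(\lambda))_\mu .
$$
\end{Thm}

\begin{Thm}\label{ThC}
The subtop cohomology property holds if and only if each component of the Dynkin diagram with at least two vertices satisfies both conditions below.
\begin{itemize}
\item[(a)] $\varrho(\alpha_i)\notin\ZZ$ for each of its vertices $i$.
\item[(b)] If it has type $G_2$, with $\alpha_1$ the short and $\alpha_2$ the long simple coroot, then $\varrho(\alpha_1)\notin\frac12+\ZZ$.
\end{itemize}
If (b) fails, then $H^5(C_0^{-2\alpha_1-\alpha_2})$ is one-dimensional.
\end{Thm}

\begin{Cor}\label{CorD}
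Assume $\varrho(\alpha_i)\notin\ZZ$ for all $i$. If (b) holds, then $\overline{\mathbb F}$ is an exact functor to factorizable sheaves commuting with duality, as in (\cite{L}, Theorem~4.11.5). If (b) fails, then $\overline{\mathbb F}(\cF_\emptyset)$ is not the intermediate extension $\cL_\emptyset$, so the conclusion of that theorem fails.
\end{Cor}

The intermediate extension property also appears as (\cite{GL}, Theorem~18.4.4). By the corollary, the case where (b) fails must be excluded from any statement of this kind.

\part{Construction of the functor $\Phi$}

\section{Zastava spaces}

\ssec{Recollections}
For $\nu=\sum n_i\alpha_i\in\Lambda^{pos}$ and a space $Y$ put $Y^{(\nu)}=\prod_i\on{Sym}^{n_i}Y$. We call $i$ the \emph{colour} of a point in the $i$-th factor. Write $\A^{(\nu)}$ when $Y=\A^1$, and $i_0$ for the inclusion of the point $\nu\cdot0$. Let $\Conf_m(Y)$ be the space of $m$ distinct ordered points of $Y$.

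For $\lambda\in\Lambda^+$ and $\mu\le\lambda$ we view $\A^{(\lambda-\mu)}$ as the space of divisors $\lambda x-D'$ of degree $\mu$. Restricting the Zastava spaces of (\cite{L}, Section~4) to it gives
$$
Z^\mu_\lambda\stackrel{j}{\hookrightarrow}Z^\mu_{\le\lambda}\hookrightarrow\overline Z{}^\mu_{\le\lambda}\stackrel{\bar\pi}{\to}\A^{(\lambda-\mu)}.
$$
Let $\pi$ be the restriction of $\bar\pi$ to $Z^\mu_{\le\lambda}$. Any object of $\Whit$ is a direct sum of objects each supported on some $\mathfrak M_{x,\le\lambda}$, and nothing below depends on the choice of $\lambda$. We use the following facts from \cite{L}. Their proofs need no hypothesis on $\varrho$.

\begin{itemize}
\item[(Z1)] The maps $j$ and $\pi$ are affine and $\bar\pi$ is proper. The scheme $Z^\mu_\lambda$ is smooth and connected of dimension $2|\lambda-\mu|$, and its fibre over $\mu x$ is $Y^\mu_\lambda$. For $\nu>0$ the complex $C_0^{-\nu}$ lies in degrees $\le2|\nu|-1$ (Sections~1.2.1, 2.3, 4.1, 4.5, 4.9).
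\item[(Z2)] The normalized pull-back $F^\mu$ from $\Whit$ to $Z^\mu_{\le\lambda}$ factorizes (Proposition~4.3.1). It is the restriction of a functor $\bar F^\mu$ to complexes on $\overline Z{}^\mu_{\le\lambda}$. Both commute with Verdier duality, which inverts $\psi$ and $\zeta$ (Proposition~4.9.1).
\item[(Z3)] The boundary $\overline Z{}^\mu_{\le\lambda}-Z^\mu_{\le\lambda}$ is stratified by the type $\theta=\theta_1+\dots+\theta_m>0$ of the defect. After ordering the defect points, a stratum becomes $Z^{\mu+\theta}_{\le\lambda}\times\Conf_m(\A^1)$, and $\bar\pi$ becomes addition of divisors. There $\bar F^\mu(\cF)$ restricts to the tensor product of $F^{\mu+\theta}(\cF)$ with a complex pulled back from $\A^{(\lambda-\mu-\theta)}\times\Conf_m(\A^1)$. The cohomology sheaves of this complex are sums of local systems associated with $\mu_N$-torsors (Theorem~4.10.1).
\end{itemize}

\sssec{}
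Trivialize the metaplectic line bundle on the affine spaces $\A^{(\lambda-\mu)}$, compatibly in $\lambda$. Twisted sheaves on these spaces and on $Z^\mu_{\le\lambda}$ become ordinary sheaves. The functions $\ev$ and $\gamma$ extend to $Z^\mu_\lambda$. With $\cG_\lambda=\ev^*\cL_\psi\otimes\gamma^*\cL_\zeta[2|\lambda-\mu|]$, (Z2) gives
$$
F^\mu(\Delta_\lambda)=j_!\cG_\lambda,\qquad F^\mu(\nabla_\lambda)=j_*\cG_\lambda,\qquad j_!\cG_0=j_*\cG_0.
$$
For $?\in\{!,*\}$ define
$$
J^\mu_?(\cF)=\pi_?F^\mu(\cF),\qquad\cA^\nu_?=J_?^{-\nu}(\cF_\emptyset).
$$
Thus $i_0^*J^\mu_!(\Delta_\lambda)=C^\mu_\lambda[2|\lambda-\mu|]$. The complexes $\cA^\nu_?$ are equivariant under translations of $\A^1$.

Consider disjoint divisors $D=\sum\eta_yy$ and $D'=\sum\eta'_{y'}y'$. By (\cite{L}, Lemma~2.5.2), the factorization isomorphism of the line bundle at $(D,D')$ is multiplication by
\begin{equation}\label{eq_res}
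c\prod_{y,y'}(y'-y)^{\pm(\eta_y,\eta'_{y'})},
\end{equation}
with a universal sign. The constants $c$ form a $2$-cocycle in the two degrees. We rescale the trivializations to make it bimultiplicative. On the locus of disjoint divisors, (Z2) gives
\begin{equation}\label{eq_fact}
J_?^{\mu-\nu}(\cF)\simeq(J^\mu_?(\cF)\boxtimes\cA^\nu_?)\otimes\cR,
\end{equation}
where $\cR$ is the pull-back of $\cL_\zeta$ by (\ref{eq_res}), with the appropriate sign. These isomorphisms are associative and commutative. They are compatible with the natural map $J_!\to J_*$.

One has $Z_0^{-\alpha_i}=\A^1\times\Gm$, where $\ev$ is a coordinate $t$ on $\Gm$ and $\gamma=t^{\pm d_i}$ (\cite{L}, proof of Proposition~4.3.4). So $\cA_?^{\alpha_i}$ is constant of rank one in degree $-1$. Off the diagonal, $\cA_?^{2\alpha_i}$ is the symmetric descent of $\cA_?^{\alpha_i}\boxtimes\cA_?^{\alpha_i}$, twisted by the Kummer sheaf of the function $((y'-y)^2)^{\pm d_i}$ on $\on{Sym}^2\A^1$. The sign is the same as for $\cR$.

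\begin{Lm}\label{Lm_perv}
For $\cF\in\Whit$ the complexes $J^\mu_!(\cF)$ and $J^\mu_*(\cF)$ are perverse.
\end{Lm}
\begin{proof}
By (\ref{eq_fact}) and (Z1), the stalk of $J^\mu_!(\Delta_\lambda)$ at a divisor with $m$ distinct points other than $x$ lies in degrees $\le-m$. So $J_!^\mu(\Delta_\lambda)$ lies in perverse degrees $\le0$, as does $F^\mu(\Delta_\lambda)$. Every $\cF$ is an iterated extension of objects $\Delta_\lambda[s]$ with $s\ge0$, so the same bounds hold for $\cF$. By duality $F^\mu(\cF)$ is perverse. Since $\pi$ is affine, $J_!^\mu(\cF)$ lies in perverse degrees $\ge0$. The statement for $J_*$ is dual.
\end{proof}

\ssec{Deformation}\label{sec_def}
Put $R=\se[[h]]$, $R_n=R/h^n$ and $\sK=\se((h))$. Let $\cL_n$ be the tensor product of $\cL_\zeta$ with the rank one $R_n$-local system on $\Gm$ on which a fixed generator of the tame fundamental group acts by $e^h$. It is multiplicative. There are exact sequences $0\to\cL_m\to\cL_{m+n}\to\cL_n\to0$.

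Replace $\cL_\zeta$ by $\cL_n$ in $\cG_\lambda$ and in $\cR$. We obtain deformations $\pi_?j_!\cG_{\lambda,n}$ of $J_?(\Delta_\lambda)$ and $\pi_?j_*\cG_{\lambda,n}$ of $J_?(\nabla_\lambda)$. In particular we obtain deformations of $\cA_?$. The exact sequences show that they are perverse and $R_n$-flat, and that $j_!\cG_{0,n}=j_*\cG_{0,n}$.

Under factorization $\ev$ is additive, and $\gamma$ is multiplicative up to (\ref{eq_res}). So the K\"unneth formula gives (\ref{eq_fact}) for the deformations, with tensor products over $R_n$. We regard these objects as perverse sheaves over $\se$ with an endomorphism $h$. The external product over $R_n$ is then the cokernel of $h\boxtimes1-1\boxtimes h$.

A \emph{module} will mean a collection $\cM=\{\cM^\mu\}$ which is either one of these deformations or $J_?(\cF)$ for some $\cF\in\Whit$. In the latter case $n=1$.

\ssec{Contraction}

\begin{Pp}\label{Pp_contr}
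If $\mu<\lambda$ are both dominant, then $i_0^!J^\mu_!(\nabla_\lambda)=0$ and $i_0^*J^\mu_*(\Delta_\lambda)=0$.
\end{Pp}
\begin{proof}
Let $\Gm$ act on $X$ by dilations. Its double cover acts on $\Omega^{1/2}$, hence on $Z=Z^\mu_{\le\lambda}$. This action preserves $Z^\mu_\lambda$. It preserves $\ev$, because residues do not depend on the coordinate. The unit $\gamma$ on the connected variety $Z^\mu_\lambda$ is an eigenfunction. So $\cG_\lambda$ is equivariant after a further finite cover of $\Gm$.

We show that the action contracts $Z$ to a point. By (\cite{L}, Remark~4.1.1), a point of $Z$ is a divisor $D$ together with a torsor under the twist of $U^-$ by $\Omega^\rho(-D)$, trivialized away from $D$ and $x$. Over $\A^1$, trivialize $\Omega^\rho(-D)$ using $dz$ and the monic equations of $D$. The torsor is trivial over $\A^1$. So the point is given by $D$ and a class in $U^-(k[z])\backslash U^-(k(z))$, and this class has a unique representative $u$ with $u(\infty)=1$.

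This is the usual description of $Z$ by based quasi-maps. Its Pl\"ucker coordinates are polynomials in the coefficients of the equations of $D$ and of the expansion of $u$ at $\infty$. These coefficients therefore generate $\mathcal O(Z)$.

For a positive root $\check\alpha$, the coordinate of $u$ along $-\check\alpha$ is a rational section
$$
\Big(\sum_{m\ge1}c_{\check\alpha,m}z^{-m}\Big)\,P_{\check\alpha}(z)^{-1}(dz)^{-\langle\rho,\check\alpha\rangle}.
$$
Here $P_{\check\alpha}$ is the monic rational function with divisor $\langle D,\check\alpha\rangle$ on $\A^1$, and it has degree $\langle\mu,\check\alpha\rangle$. Hence dilation by $s$ multiplies $c_{\check\alpha,m}$ by $s^{m+\langle\mu+\rho,\check\alpha\rangle}$. These exponents are positive, as are the weights of the coefficients of $D$. So $Z$ contracts to the point $o$ given by $D=\mu x$ and $u=1$. This point lies over $\mathfrak M_{x,\mu}$, hence outside $Z^\mu_\lambda$.

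For an equivariant complex on a contracting affine $\Gm$-scheme, $\RG$ is the stalk and $\RG_c$ is the costalk at the fixed point \cite{Br}. Apply this to $\A^{(\lambda-\mu)}$ and to $Z$. We get
$$
i_0^*\pi_*j_!\cG_\lambda=\RG(Z,j_!\cG_\lambda)=(j_!\cG_\lambda)_o=0.
$$
Dually, $i_0^!\pi_!j_*\cG_\lambda=0$.
\end{proof}

\section{Passage to the complex plane}

\ssec{Tame complexes}
A \emph{Kummer sheaf} is a pull-back of $\cL_\zeta$ by an invertible function. A decomposition $\nu=\nu_0+\nu_1+\dots+\nu_m$ with $\nu_1,\dots,\nu_m>0$ gives a map
$$
g:\Conf_m(\Gm)\to\A^{(\nu)},\qquad(y_a)\mapsto\nu_0\cdot0+\sum\nu_ay_a.
$$
The images of these maps stratify $\A^{(\nu)}$. We define three thick triangulated categories of complexes on $\A^{(\nu)}$.
\begin{itemize}
\item \emph{Tame} complexes are generated by the $g_!\cK$, with $\cK$ a Kummer sheaf.
\item \emph{Invariant} complexes are defined in the same way, with $\nu_0=0$ and $\Conf_m(\A^1)$ in place of $\Conf_m(\Gm)$.
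\item \emph{Negligible} complexes are generated by the $\on{add}_*(K\boxtimes K')$. Here $K$ is tame on $\A^{(\nu-\theta)}$, $K'$ is invariant on $\A^{(\theta)}$, $\theta>0$, and $\on{add}$ is addition of divisors.
\end{itemize}
We define tame complexes in the same way on products of the spaces $\A^{(\nu)}$, and on locally closed unions of strata in such products.

\begin{Lm}\label{Lm_transfer}
The three categories are stable under Verdier duality. Tame complexes over $k$ are equivalent to tame complexes over $\CC$, in the analytic topology. The equivalence preserves Kummer sheaves and perversity. It commutes with tensor products, with direct and inverse images under addition maps, and with the functors attached to inclusions of unions of strata.
\end{Lm}
\begin{proof}
Let $S=\on{Spec}W(\overline{\mathbb F}_p)$, with geometric points $\on{Spec}k$ and $\on{Spec}\CC$. All the generators are defined over $S$.

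First consider $\A^m$ with the arrangement $y_a=y_b$, $y_a=0$. Its wonderful compactification is smooth and proper over $\ZZ$. The boundary is a relative normal crossing divisor, whose strata are products of complements of arrangements of the same kind. Kummer sheaves are tamely ramified along this divisor. Hence the direct image to $\A^m$ of a Kummer sheaf on a stratum is tame, and it commutes with base change on $S$. Its cohomology is constant over $S$ (\cite{SGA}, Th.\ finitude, Appendice). This gives stability under duality.

These are also the hypotheses of (\cite{BBD}, 6.1.8--6.1.10). It follows that restriction from $S$ to either geometric point is an equivalence on tame complexes, with the stated compatibilities.

Now let $u:\A^{|\nu|}\to\A^{(\nu)}$ be the quotient map. The functors $u_*$ and $u^*$ preserve tameness and commute with base change. Every complex $K$ is a direct summand of $u_*u^*K$, because $\se$ has characteristic zero. The assertions for $\A^{(\nu)}$ follow by adjunction and passage to direct summands. Negligible complexes are stable under duality because $\on{add}$ is finite.
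\end{proof}

\begin{Pp}\label{Pp_negl}
Every module is tame, and $\cA^\nu_?$ is invariant. For $\cF\in\Whit$ the cone of $J^\mu_!(\cF)\to J^\mu_*(\cF)$ is negligible.
\end{Pp}
\begin{proof}
By translation equivariance, $\cA^\nu_?$ is constant along the main diagonal. By (\ref{eq_fact}), the cohomology sheaves of $g^*\cM^\mu$ are therefore iterated extensions of Kummer sheaves. A sheaf on a stratum is a direct summand of the direct image of its pull-back to the ordered configuration space. The first two assertions follow.

For the last assertion, factor the map as
$$
J^\mu_!(\cF)\to\bar\pi_*\bar F^\mu(\cF)\to J^\mu_*(\cF).
$$
The cone of the first arrow is filtered by the contributions of the boundary strata in (Z3). The space $\A^{(\lambda-\mu-\theta)}\times\Conf_m(\A^1)$ has trivial Picard group, and its units are constant multiples of monomials in the $y_a-y_b$. So any $\mu_N$-torsor on it gives a Kummer sheaf pulled back from the second factor. Each contribution thus lies in the thick category generated by the objects $\on{add}_*(J_!^{\mu+\theta}(\cF)\boxtimes g_!\cK)$, and is negligible.

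By (Z2), the cone of the second arrow is dual, up to a shift, to the cone of the first arrow for the dual of $\cF$. So it is negligible too.
\end{proof}

\ssec{Trivializations of $\cR$}\label{sec_triv}
From now on we regard all modules as analytic sheaves over $\CC$. Put $v=qe^{h/2}\in R$. This element is transcendental over $\mathbb Q$.

Trivialize $\cR$, multiplicatively in $D$ and $D'$, on the locus where all the $y'-y$ are positive real. Any continuous determination of the arguments $\arg(y'-y)$ then gives a trivializing section. For two points with coefficients $\eta,\eta'$, write $s_\varphi$ for the section attached to the argument $\varphi$. We choose the embedding $W(\overline{\mathbb F}_p)\to\CC$ and the generator in Section~\ref{sec_def} so that
\begin{equation}\label{eq_mon}
s_\varphi=v^{2(\eta,\eta')}s_{\varphi+2\pi}.
\end{equation}

Take simple points $y_i$ and $y_j$ of colours $i$ and $j$, with $y_j-y_i>0$. By commutativity of factorization, either point can play the role of $y'$. The section given by $\arg(y_j-y_i)=0$ is then a multiple $b_{ij}$ of the section given by $\arg(y_i-y_j)=\pi$. Formula (\ref{eq_mon}) gives $b_{ij}b_{ji}=v^{2(\alpha_i,\alpha_j)}$. The description of $\cA_?^{2\alpha_i}$ gives $b_{ii}=v_i^2$. Multiplying the initial trivialization by a bicharacter, we arrange that
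$$
b_{ij}=v^{(\alpha_i,\alpha_j)}\quad\text{for all }i,j.
$$
We make the same choices for $?=!$ and $?=*$, compatibly in $n$.

\section{Cohomology along a ray}

\ssec{}
Let $\RR_+=[0,\infty)$. For a module $\cM$ over $\cA=\cA_?$ put
$$
M_\mu=\RG_c(\RR_+^{(\lambda-\mu)},\cM^\mu),\qquad A_\nu=\RG_c(\RR^{(\nu)},\cA^\nu).
$$
Isotopies of $\CC$ fixing $0$ preserve the strata, so they induce isomorphisms between such cohomology groups. For $\cA$ the isotopies need not fix $0$. We use this without further comment.

\begin{Lm}\label{Lm_kill}
If $K$ is negligible, then $\RG_c(\RR_+^{(\nu)},K)=0$. Hence $J_!\to J_*$ induces an isomorphism on $M$, both for $\cF\in\Whit$ and for the deformations. For $\cM=\cA$ one has $M=M_0=R_n$.
\end{Lm}
\begin{proof}
The preimage of $\RR_+^{(\nu)}$ under $\on{add}$ is $\RR_+^{(\nu-\theta)}\times\RR_+^{(\theta)}$. By the K\"unneth formula it suffices to treat an invariant complex on $\CC^{(\theta)}$ with $\theta>0$. Translation identifies $\RR_+^{(\theta)}$ with the product of $\RR_+$ and the space of configurations with minimum $0$. The complex is constant along the first factor, and $\RG_c(\RR_+,\se)=0$. The other assertions follow from Proposition~\ref{Pp_negl} and the filtration by powers of $h$.
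\end{proof}

\sssec{Products and coproducts}
Extension by zero from the configurations that avoid the point $1$ gives, by (\ref{eq_fact}), maps $A\otimes M\to M$ and $A\otimes A\to A$. The part of the divisor lying to the right of $1$ is written as the left factor, and $\cR$ is trivialized by the argument $0$.

Let $f(w)=\on{dist}(w,\RR_+)$ and $\Pi=\{f\le1\}$. For $s>0$ let $\Gamma_s=\{f=s\}$. This curve consists of two horizontal half-lines joined by a semicircle. Identify $\RG_c(\Gamma_s^{(\nu)},\cA^\nu)$ with $A_\nu$ by extension by zero from the upper half-line, oriented from left to right.

On the contractible set $\{f(y)<f(y')\}$ we use the determination of $\arg(y'-y)$ that lies in $(0,\pi)$ on the upper half-lines. With it, (\ref{eq_fact}) identifies the stalk of $f_!\cM^\mu$ at the point $\nu_0\cdot0+\sum\nu_as_a$, where $0<s_1<\dots<s_m$, with
\begin{equation}\label{eq_cell}
M_{\lambda-\nu_0}\otimes A_{\nu_1}\otimes\dots\otimes A_{\nu_m}.
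\end{equation}
The complex $f_!\cM^\mu$ is constructible for the decomposition of $\RR_+^{(\lambda-\mu)}$ into the cells indexed by $(\nu_0,\dots,\nu_m)$. Since $[0,1]^{(\lambda-\mu)}$ is a compact cone, restriction gives an isomorphism $\RG_c(\Pi^{(\lambda-\mu)},\cM^\mu)\to M_\mu$. Restricting instead to the configurations in $\RR_+\sqcup\Gamma_1$ gives a map $M\to M\otimes A$.

In the same way, the strip $0\le\on{Im}w\le1$ and its two edges give a map $A\to A\otimes A$, the upper edge giving the second factor. Cutting into three pieces shows that these operations are associative and coassociative. They are functorial in $\cM$ and compatible with $J_!\to J_*$.

\begin{Pp}\label{Pp_bar}
The complexes $M_\mu$ and $A_\nu$ are finite free $R_n$-modules in degree $0$. So $M$ is a left module over $A$, and also over the graded dual $A^\vee$ of the coalgebra $A$. For $n=1$,
$$
H^{-m}(i_0^*\cM^\mu)=\Tor_m^A(\se,M)_\mu,\qquad H^m(i_0^!\cM^\mu)=\Ext^m_{A^\vee}(\se,M)_\mu.
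$$
\end{Pp}
\begin{proof}
The first assertion reduces to $n=1$ by the exact sequences of Section~\ref{sec_def}. An $m$-dimensional cell of $\RR_+^{(\nu)}$ or $\RR^{(\nu)}$ lies in a stratum of complex dimension $m$. There the stalks of our perverse sheaves lie in degrees $\le-m$. So $M_\mu$ and $A_\nu$ lie in degrees $\le0$.

By conicity, $i_0^!\cM^\mu=\RG_c(\CC^{(\lambda-\mu)},\cM^\mu)$. Computing this with $f_!$ and the cells gives a filtration whose pieces are the complexes (\ref{eq_cell}) shifted by $[-m]$.

Take first $\cM=\cA$ and $\nu>0$. By Lemma~\ref{Lm_kill} the pieces are $A_\nu[-1]$ and terms with $m\ge2$. By induction on $\nu$ the latter lie in degrees $\ge2$. The costalk lies in degrees $\ge1$, because $\cA^\nu$ is perverse and invariant. Hence $A_\nu$ lies in degrees $\ge0$.

For general $\cM$ the pieces are $M_\mu$ and terms with $m\ge1$. By induction on $\lambda-\mu$ the latter lie in degrees $\ge1$. The costalk lies in degrees $\ge0$, hence so does $M_\mu$.

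The costalk is thus computed by the cellular complex with terms $M\otimes A_{>0}^{\otimes m}$ in degree $m$. Its differential is the alternating sum of the generization maps, which are the coproducts. This is the cobar complex.

For the stalk, let $K$ be the restriction of $\cM^\mu$ to the cone $\RR_+^{(\lambda-\mu)}$. Then $i_0^*\cM^\mu$ is the cohomology of this cone with coefficients in $K$. Filter it by supports in the skeleta. An $m$-cell contributes the costalk of $K$ at one of its points, shifted by $[m]$. That costalk is the compactly supported cohomology of a small neighbourhood, so it is again (\ref{eq_cell}). The maps between neighbouring cells are extensions by zero, which are the products. We obtain the bar complex.
\end{proof}

\ssec{Commutation relations}
Let $a_i$ be a basis vector of $A_{\alpha_i}$, and let $\partial_i\in A^\vee$ be the dual vector. It acts on $A$ and on $M$ through the coproducts.

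\begin{Pp}\label{Pp_comm}
For $y\in A$ and $m\in M_\mu$,
\begin{align}
\partial_i(a_jy)&=v^{(\alpha_i,\alpha_j)}a_j\partial_i(y)+\delta_{ij}\,y,\label{eq_leib}\\
\partial_i(a_jm)&=v^{(\alpha_i,\alpha_j)}a_j\partial_i(m)+\delta_{ij}(1-v^{-2(\alpha_i,\mu)})\,m.\label{eq_yd}
\end{align}
\end{Pp}
\begin{proof}
Let $V_1$ and $V_2$ be the open parts of $\Pi$ where $\on{Re}w<1$ and $\on{Re}w>1$. Put $V=V_1\sqcup V_2$ and $\Gamma=\RR_+\sqcup\Gamma_1$. Extension by zero from the configurations in $V$, followed by restriction to those in $\Gamma$, equals restriction to the configurations in $V\cap\Gamma$ followed by extension by zero.

Apply both compositions to $a_j\otimes m$. This class lives on the configurations with exactly one point $y_j$ in $V_2$, of colour $j$. In the target, keep the component with exactly one point $y_i$ on $\Gamma_1$, of colour $i$. The first composition gives $\partial_i(a_jm)$. The second is a sum of three contributions.

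\begin{itemize}
\item[1)] The point $y_j$ lies on $\RR_+$ and $y_i$ lies on $\Gamma_1\cap V_1$. This gives $a_j\partial_i(m)$, up to the trivialization of $\cR$ for the pair $(y_i,y_j)$. The product uses $|\arg(y_j-y_i)|<\pi/2$, and the coproduct uses $|\arg(y_i-y_j)-\pi|<\pi/2$. The ratio is $b_{ij}$.
\item[2)] One has $i=j$, and $y_i=y_j$ lies on the upper edge of $V_2$. The orientations and the arguments agree, so this gives $m$.
\item[3)] One has $i=j$, and $y_i=y_j$ lies on the lower edge of $V_2$. The orientation is reversed. The argument used by the coproduct exceeds that used by the product by $2\pi$, relative to every point of the remaining divisor. That divisor has degree $\mu$, and $y_i$ has coefficient $-\alpha_i$. By (\ref{eq_mon}) this gives $-v^{-2(\alpha_i,\mu)}m$.
\end{itemize}

This proves (\ref{eq_yd}). For (\ref{eq_leib}) use the strip in place of $\Pi$. Then the third contribution does not occur.
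\end{proof}

\part{Properties of the functor $\Phi$}

\section{Identification of the lattices}

\ssec{}
Pass to the limit over $n$. From $\cA_!$ and $\cA_*$ we get graded $R$-algebras $A_!$ and $A_*$, which are also coalgebras, and a homomorphism $A_!\to A_*$. From $\Delta_\lambda$ and $\nabla_\lambda$ we get graded $R$-modules $\sD(\lambda)$ and $\sN(\lambda)$. All their graded components are finite free.

By Lemma~\ref{Lm_kill}, each of $\sD(\lambda)$ and $\sN(\lambda)$ can be computed with either $J_!$ or $J_*$. So both $A_!^\vee$ and $A_*$ act on it, and $A_!$ acts through $A_*$. A bar will denote reduction modulo $h$, which gives back the objects for $n=1$. We write $\ff_R$, $\ff^*_R$ and $\ff_\sK$ for the extensions of scalars along $v\mapsto qe^{h/2}$.

\begin{Lm}\label{Lm_rank}
In degree $\nu$, both $A_!$ and $A_*$ have rank $\dim\ff_\nu$. The characters of $\sD(\lambda)$ and $\sN(\lambda)$ equal the Weyl character $\on{ch}W(\lambda)$.
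\end{Lm}
\begin{proof}
The Casselman--Shalika formula \cite{CS} for the field $\mathbb F_Q((t))$ reads
$$
\sum_\mu Q^{-|\lambda-\mu|}e^\mu\sum_{y\in Y^\mu_\lambda(\mathbb F_Q)}\psi(\on{tr}\ev(y))=\on{ch}W(\lambda)\prod_{\alpha>0}(1-Q^{-1}e^{-\alpha}).
$$
It holds for all powers $Q$ of $p$. So putting $Q=1$ on the right gives the Euler characteristics of the sheaves $\ev^*\cL_\psi$ on $Y^\mu_\lambda$. Tensoring $\gamma_!\ev^*\cL_\psi$ with $\cL_\zeta$ changes neither ranks nor Swan conductors. By the Grothendieck--Ogg--Shafarevich formula we conclude that
$$
\sum_\mu\chi(C^\mu_\lambda)e^\mu=\on{ch}W(\lambda)\prod_{\alpha>0}(1-e^{-\alpha}).
$$
By the bar complex, the left side is $\on{ch}\sD(\lambda)/\on{ch}A_!$, where $A_{!,\nu}$ is given weight $-\nu$. By duality and the cobar complex for $J_*(\nabla_\lambda)$, the same series equals $\on{ch}\sN(\lambda)/\on{ch}A_*$. The case $\lambda=0$ gives the characters of $A_!$ and $A_*$, and the rest follows.
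\end{proof}

\sssec{}
Let $\theta_i$ be a basis vector of $A_{*,\alpha_i}$. The map $A_{!,\alpha_i}\to A_{*,\alpha_i}$ is the map from $H^1_c$ to $H^1$ of $\Gm$, with coefficients in $\cL_\psi$ tensored with a Kummer system of monodromy $v_i^{\pm2}$. Its cone is the local cohomology of this sheaf at $0$, since the extension at $\infty$ is clean. So its cokernel is $R/(1-v_i^2)$.

We choose the basis vector $a_i\in A_{!,\alpha_i}$ that maps to $(v_i-v_i^{-1})\theta_i$. From now on $\partial_i$ denotes the dual vector in $A_!^\vee$.

\begin{Lm}\label{Lm_generic}
Over $\sK$ the map $A_!\to A_*$ is an isomorphism. The generators $\theta_i$ identify $A_*\otimes\sK$ with $\ff_\sK$, and the generators $\partial_i$ identify $A_!^\vee\otimes\sK$ with $\ff_\sK$. Under these identifications both $A_*$ and $A_!^\vee$ contain $\ff_R$, and $A_*$ is stable under every $\ir$.
\end{Lm}
\begin{proof}
Compare (\ref{eq_leib}) with (\ref{eq_ir}). The pairing between words in the $\partial_i$ and words in the $a_j$ is Lusztig's form on the free algebra, up to reversal of words and a nonzero factor depending only on the degree. Its rank in degree $\nu$ is $\dim\ff_\nu$. By Lemma~\ref{Lm_rank} this is the rank of $A_{!,\nu}$.

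So over $\sK$ the $a_i$ generate $A_!$ and the $\partial_i$ generate $A_!^\vee$. In both cases the relations are the radical of the form, which is stable under reversal. The same argument applies to $A_*$ and $A_*^\vee$. It also shows that the vector dual to $\theta_i$ acts on $A_*$ by $\ir$.

For $m\ge2$, the scheme $Y_0^{-m\alpha_i}$ is $\Gm\times\A^{m-1}$. The function $\ev$ is a coordinate on $\A^{m-1}$, and the unit $\gamma$ depends only on the factor $\Gm$. Hence $i_0^*\cA_!^{m\alpha_i}=0$ for $n=1$, and dually $i_0^!\cA_*^{m\alpha_i}=0$. By Proposition~\ref{Pp_bar} and Nakayama's lemma, $A_!$ and $A_*^\vee$ have no new generators in the degrees $m\alpha_i$. So $A_{!,m\alpha_i}$ is spanned by $a_i^m$, and $A^\vee_{*,m\alpha_i}$ is spanned by $(\ir)^m$.

By (\ref{eq_leib}), both $\partial_i^m(a_i^m)$ and $(\ir)^m(\theta_i^m)$ equal $[m]_i!$ times a power of $v$. Therefore $\partial_i^{(m)}\in A_!^\vee$ and $\theta_i^{(m)}\in A_*$.
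\end{proof}

\sssec{}\label{sec_action}
On the weight $\mu$ part of $\sD(\lambda)$ or $\sN(\lambda)$ define
$$
F_i=\theta_i,\qquad E_i=v^{(\alpha_i,\mu+\alpha_i)}\partial_i.
$$
This rescaling multiplies a word in the $\partial_i$ by a power of $v$ that depends only on its degree and on $\mu$. So it defines a new action $y\mapsto y^+$ of $A_!^\vee$. Formula (\ref{eq_yd}) becomes
$$
E_iF_j-F_jE_i=\delta_{ij}\,[\langle\mu,\check\alpha_i\rangle]_i\quad\text{on weight }\mu.
$$
The Serre relations hold by Lemma~\ref{Lm_generic}. So $\sD(\lambda)\otimes\sK$ and $\sN(\lambda)\otimes\sK$ are modules over the generic quantum group. By Lemma~\ref{Lm_rank}, each is the simple module $V(\lambda)$.

We thus view $\sD(\lambda)$ and $\sN(\lambda)$ as lattices in $V(\lambda)$, with highest weight line $Rm_\lambda$. They are stable under $y^+$ for $y\in A_!^\vee$, and under $y^-$ for $y\in A_*$. In particular they are stable under all divided powers, and hence under the operators $T_i^{\pm1}$ (\cite{Lu}, 5.2.1).

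\begin{Lm}\label{Lm_cyclic}
One has $\sD(\lambda)=A_*m_\lambda$. Every vector of $\overline{\sN}(\lambda)$ killed by the augmentation ideal of $\bar A_!^\vee$ has weight $\lambda$.
\end{Lm}
\begin{proof}
By Nakayama's lemma it suffices to show that
$$
\Tor_0^{\bar A_*}(\se,\overline{\sD}(\lambda))_\mu=0,\qquad\Ext^0_{\bar A_!^\vee}(\se,\overline{\sN}(\lambda))_\mu=0
$$
for $\mu<\lambda$. If $\mu$ is dominant, this follows from Propositions~\ref{Pp_contr} and~\ref{Pp_bar}.

Otherwise $\langle\mu,\check\alpha_i\rangle=-m<0$ for some $i$. Then $T_i$ exchanges the weight spaces $\mu$ and $\mu+m\alpha_i$ of each lattice. From weight $\mu+m\alpha_i$ it acts by an $R$-combination of the operators $F_i^{(b+m)}E_i^{(b)}$. Its surjectivity gives the first vanishing. From weight $\mu$ it acts by an $R$-combination of the operators $F_i^{(b)}E_i^{(b+m)}$. Its injectivity modulo $h$ gives the second.
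\end{proof}

\ssec{}
Let $W_R(\lambda)=\ff_R^-m_\lambda$ be the Weyl lattice. Let $H_R(\lambda)$ be the dual Weyl lattice. It consists of those $m\in V(\lambda)$ for which the weight $\lambda$ components of $\ff_R^+m$ lie in $Rm_\lambda$.

\begin{Thm}\label{Th_latt}
One has $A_*=\ff_R$, $A_!^\vee=\ff_R$ and $A_!=\ff^*_R$. Moreover $\sD(\lambda)=W_R(\lambda)$ and $\sN(\lambda)=H_R(\lambda)$.
\end{Thm}
\begin{proof}
\emph{Step 1.} An element $y\in\ff_{\sK,\nu}$ lies in $A_*$ if and only if $y^-$ preserves every $\sD(\lambda)$. Indeed, if it does, then $y^-m_\lambda\in A_*m_\lambda$ by Lemma~\ref{Lm_cyclic}. The map $y\mapsto y^-m_\lambda$ is injective on $\ff_{\sK,\nu}$ when $\lambda$ is deep in the dominant chamber, so $y\in A_*$.

The operators $T_i$ preserve each $\sD(\lambda)$, and conjugation by them realizes the automorphisms $T_i$. Hence, if $y\in A_*$ and $T_i^{-1}y\in\ff_\sK$, then $T_i^{-1}y\in A_*$.

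\emph{Step 2.} Fix a reduced word $i_1,\dots,i_n$ for $w_0$. Suppose that $y\in A_*$ lies in the $\sK$-span of the PBW monomials of the word $i_s,\dots,i_n$. We show by descending induction on $s$ that its coefficients lie in $R$. For the empty word this says that $A_{*,0}=R$.

Put $i=i_s$ and write $y=\sum_c\theta_i^{(c)}y_c$. Here $T_i^{-1}y_c$ lies in the span for the word $i_{s+1},\dots,i_n$. So $\ir(y_c)=0$, and
$$
(\ir)^c(\theta_i^{(c)}y_c)=v_i^{c(c-1)/2}y_c,\qquad(\ir)^c(\theta_i^{(b)}y_b)=0\quad\text{for }b<c.
$$
The algebra $A_*$ is stable under $\ir$ and contains the $\theta_i^{(c)}$. Descending induction on $c$ therefore gives $y_c\in A_*$ for all $c$. By Step~1, $T_i^{-1}y_c\in A_*$, and the induction hypothesis applies.

For $s=1$ we obtain $A_*\subset\ff_R$. Hence $A_*=\ff_R$ and $\sD(\lambda)=W_R(\lambda)$.

\emph{Step 3.} The Weyl lattice is also equal to $\ff_R^+m'$, where $m'$ is its extremal vector of lowest weight. If $y\in A^\vee_{!,\nu}$, then $y^+m'\in\sD(\lambda)=\ff_R^+m'$. For $\lambda$ deep in the dominant chamber this gives $y\in\ff_R$. So $A_!^\vee=\ff_R$.

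On $\ff_\sK=A_!\otimes\sK$ the operator $\partial_i$ is $(v_i-v_i^{-1})^{-1}\ir$. By (\ref{eq_ir}), $\{\theta_iy,y'\}=v_i\{y,\partial_iy'\}$. Reversal of words preserves $\ff_R$. So $A_!$, which is the lattice dual to $A_!^\vee$, equals $\ff^*_R$.

\emph{Step 4.} Since $\sN(\lambda)$ is stable under $\ff_R^+$, it is contained in $H_R(\lambda)$. The kernel of $\overline{\sN}(\lambda)\to H(\lambda)$ is an $\ff_q^+$-submodule with no vector of weight $\lambda$. If it were nonzero, a vector of maximal weight in it would contradict Lemma~\ref{Lm_cyclic}. So the map is injective. The ranks agree, so the two lattices are equal.
\end{proof}

\section{The equivalence}

\ssec{Proof of Theorem~\ref{ThA}}
Let $\cB$ be the category of finite-dimensional $\Lambda$-graded $\ff_q$-modules on which $\theta_i$ raises weights by $\alpha_i$. For $\cF\in\Whit$ put
$$
\Phi(\cF)=\bigoplus_\mu\RG_c\big(\RR_+^{(\lambda-\mu)},J_!^\mu(\cF)\big).
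$$
The algebra $\bar A_!^\vee=\ff_q$ acts on it, with the rescaling of Section~\ref{sec_action}. By Lemma~\ref{Lm_perv} and Proposition~\ref{Pp_bar}, $\Phi$ is exact. By Theorem~\ref{Th_latt}, it sends $\Delta_\lambda$ and $\nabla_\lambda$ to the restrictions of $W(\lambda)$ and $H(\lambda)$. Every simple object is a quotient of some $\Delta_\lambda$, so $\Phi$ takes values in $\cB$. The canonical map $\Delta_\lambda\to\nabla_\lambda$ induces an isomorphism in weight $\lambda$.

The stratum $\mathfrak M_{x,\lambda}$ has the cohomology of a point. So in the derived category of twisted sheaves, $\on{RHom}(\Delta_\lambda,\nabla_\mu)$ is $\se$ for $\lambda=\mu$ and is zero otherwise. By (\cite{BGS}, Sections~3.2 and 3.3), $\Whit$ is a highest weight category, and the same formula holds in $\on{D}^b(\Whit)$.

On the quantum side we use Kempf's vanishing theorem, which holds at all roots of unity (\cite{RH}, \cite{Wo}). It has two standard consequences, proved as in (\cite{J}, II.4.7 and II.4.13).
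\begin{itemize}
\item Restriction $\on{D}^b(\Rep)\to\on{D}^b(\cB)$ is fully faithful.
\item $\on{RHom}(W(\lambda),H(\mu))$ is $\se$ for $\lambda=\mu$ and is zero otherwise.
\end{itemize}
Both categories split according to the cosets of the coroot lattice, so it is enough to know these facts for the simply-connected root datum.

Therefore $\Phi:\on{D}^b(\Whit)\to\on{D}^b(\cB)$ induces isomorphisms on all the complexes $\on{RHom}(\Delta_\lambda,\nabla_\mu)$. The $\Delta_\lambda$ generate the source as a triangulated category, and so do the $\nabla_\mu$. Hence $\Phi$ is fully faithful. Its essential image is generated by the $W(\lambda)$, so it is $\on{D}^b(\Rep)$. Both $\Phi$ and restriction are t-exact and conservative. Passing to hearts gives the equivalence. \qed

\ssec{Proof of Theorem~\ref{ThB}}
One has $C^\mu_\lambda[2|\lambda-\mu|]=i_0^*J_!^\mu(\Delta_\lambda)$. By Proposition~\ref{Pp_bar}, its cohomology in degree $-m$ is $\Tor_m^{\bar A_!}(\se,\overline{\sD}(\lambda))_\mu$. By Theorem~\ref{Th_latt}, $\bar A_!=\ff^*_q$ and $\overline{\sD}(\lambda)=W(\lambda)$. The action is through $\bar A_*=\ff_q$. \qed

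\section{Subtop cohomology}

\ssec{Proof of Theorem~\ref{ThC}}
By Theorem~\ref{ThB}, $H^{2|\nu|-1}(C_0^{-\nu})$ is the space of indecomposable elements of $\ff^*_q$ in degree $\nu$. So the subtop property says that $\ff_q^*$ is generated by the $a_i$. This can be checked on each component of the Dynkin diagram, so we assume the diagram connected.

By (\ref{eq_ir}), left multiplication by $a_i$ on $\ff_q^*$ is adjoint, up to a unit, to $\ir$ on $\ff_q$. Hence the property fails exactly when some nonzero element of $\ff_q$ of positive degree is killed by every $\ir$. In rank one, $\ff_q^*=\se[a_i]$ and the property holds. Assume from now on that the rank is at least two.

\sssec{Sufficiency}
Assume (a) and (b). By (a), every $v_i-v_i^{-1}$ is a unit of $R$. We claim that $[m]_i$ is a unit for $1\le m\le-\langle\alpha_j,\check\alpha_i\rangle$. If $m=-\langle\alpha_j,\check\alpha_i\rangle>1$, then $q_i^{2m}=q_j^2\ne1$, so $[m]_i$ is a unit. The only remaining case is $[2]_1$ in type $G_2$. It is a unit because $q_1^2\ne-1$, by (b).

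Let $\mathsf U$ be the $R$-subalgebra of the generic quantum group generated by the $E_i$, $F_i$ and $K_i^{\pm1}$. The formulas for $T_i$ on the generators (\cite{Lu}, 37.1.3) involve only the denominators just considered. So $T_i\mathsf U\subset\mathsf U$.

The commutation relations give $\mathsf U=\mathsf U^-\mathsf U^0\mathsf U^+$, where the factors are generated by the $F_i$, the $K_i^{\pm1}$ and the $E_i$. By the triangular decomposition over $\sK$, one has $\mathsf U\cap\ff_\sK^+=\mathsf U^+$. So every root vector $\theta_\beta$ lies in the $R$-algebra generated by the $\theta_i$. By the basis of Section~\ref{sec_q}, this algebra is $\ff^*_R$. Thus the $a_i$ generate $\ff^*_q$.

\sssec{Necessity of (a)}
If (a) fails, then $q_j^2=1$ for a long simple coroot $\alpha_j$. Let $i$ be a neighbour of $j$, so that $(\alpha_i,\alpha_j)=-d_j$. The element $\theta_i\theta_j-q^{(\alpha_i,\alpha_j)}\theta_j\theta_i$ is nonzero in $\ff_q$. By (\ref{eq_ir}) it is killed by $\ir$ and by ${}_jr$, and trivially by the other operators. So the property fails.

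\sssec{Necessity of (b)}
Consider type $G_2$ with $q_1^2=-1$. In degree $\nu=2\alpha_1+\alpha_2$, the lattice $\ff_\ZZ$ has the basis $\theta_1^{(2)}\theta_2$, $\theta_1\theta_2\theta_1$, $\theta_2\theta_1^{(2)}$. Formula (\ref{eq_ir}) gives the following values.
$$
\begin{array}{c|ccc}
&\theta_1^{(2)}\theta_2&\theta_1\theta_2\theta_1&\theta_2\theta_1^{(2)}\\[2pt]\hline
{}_1r&v_1\theta_1\theta_2&\theta_2\theta_1+v_1^{-1}\theta_1\theta_2&v_1^{-2}\theta_2\theta_1\\[2pt]
{}_2r&v_1^{-6}\theta_1^{(2)}&v_1^{-3}[2]_1\theta_1^{(2)}&\theta_1^{(2)}
\end{array}
$$
At any specialization, the kernel of ${}_1r$ is spanned by
$$
y=\theta_1^{(2)}\theta_2-v_1^2\,\theta_1\theta_2\theta_1+v_1^4\,\theta_2\theta_1^{(2)}.
$$
One computes
$$
{}_2r(y)=v_1^{-6}(1-v_1^4)(1-v_1^6)\,\theta_1^{(2)},
$$
which vanishes at $v=q$. So $a_1\ff^*_q+a_2\ff^*_q$ has codimension one in degree $\nu$.

In the smaller degrees $\ff_q^*$ is generated by $a_1$ and $a_2$. This is clear for the multiples of a simple coroot. In degree $\alpha_1+\alpha_2$ it holds because $q^{2(\alpha_1,\alpha_2)}=-1\ne1$. So the space of indecomposables in degree $\nu$ is one-dimensional, that is, $\dim H^5(C_0^{-\nu})=1$. Theorem~\ref{ThC} is proved. \qed

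\ssec{Proof of Corollary~\ref{CorD}}
The first assertion follows from Theorem~\ref{ThC} and (\cite{L}, Theorem~4.11.5).

Suppose that (b) fails, and let $\nu=2\alpha_1+\alpha_2$. We compute the stalk of $\overline{\mathbb F}(\cF_\emptyset)$ at $-\nu x$ as in (\cite{L}, proof of Proposition~4.11.2). The open stratum contributes $C_0^{-\nu}[6]$.

A boundary stratum of defect $\theta$ contributes the tensor product of $i_0^*\cA_!^{\nu-\theta}$ with a complex in degrees $\le-2$. That complex vanishes unless $(\theta,\Lambda)\subset N\ZZ$. Since $(\nu,\alpha_1)=d_1\notin N\ZZ$, only defects $\theta\ne\nu$ occur. By (Z1) the boundary therefore contributes only in degrees $\le-3$.

Hence $H^5(C_0^{-\nu})\ne0$ injects into $H^{-1}$ of the stalk. Along the main diagonal, the stalks of the intermediate extension $\cL_\emptyset$ lie in degrees $\le-2$. So $\overline{\mathbb F}(\cF_\emptyset)\not\simeq\cL_\emptyset$. \qed

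\end{document}
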